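\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm,times}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\LL{\Lambda}
\def\mm{{\mathfrak m}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\bt{{\bar\theta}}
\def\bu{{\bar u}}
\def\Im{\operatorname{Im}}

\title[Blow up for a supercritical incompressible active scalar]{Finite time blow up for a supercritical incompressible active scalar without forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

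\begin{document}

\begin{abstract}
We construct smooth periodic solutions of the two dimensional incompressible porous medium equation with dissipation $\LL^\alpha$, $0<\alpha\le 10^{-6}$, that blow up in finite time. There is no force and no boundary. This equation has the same scaling and maximum principle as the surface quasi-geostrophic equation, and is globally regular for $\alpha\ge1$. Hence the regularity theory for critical incompressible active scalars does not extend to the whole supercritical range.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An incompressible active scalar is a quantity carried by a divergence free flow that it generates itself. With fractional dissipation it obeys
\begin{align}
\partial_t\theta+u\cdot\nabla\theta+\LL^\alpha\theta=0,\qquad \theta(\cdot,0)=\theta_0,\label{eq:1}
\end{align}
where $\LL=(-\Delta)^{1/2}$ and, in this paper, $x\in\TT^2=\RR^2/(2\pi\ZZ)^2$. Two velocity laws of order zero come directly from physics. One is the surface quasi-geostrophic (SQG) law $u=\nabla^\perp\LL^{-1}\theta$ \cite{CMT}. The other is Darcy's law
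\begin{align}
u=-\theta e_2-\nabla p,\qquad \nabla\cdot u=0,\label{eq:2}
\end{align}
with periodic pressure, which gives the incompressible porous medium (IPM) equation. In both cases $\|\theta\|_{L^\infty}$ cannot increase, and $\alpha=1$ is the critical exponent. Global regularity at $\alpha=1$ was proved for SQG in \cite{KNV,CV} and for IPM in \cite{CCGO}. Dabkowski, Kiselev and Vicol \cite{DKV} showed that the modulus of continuity method of \cite{KNV} survives a doubly logarithmic loss of critical scaling. With Silvestre \cite{DKSV} they reached a logarithmic loss, and proved that their condition is sharp for the Burgers equation. The argument of \cite{DKV} sees the velocity law only through size and cancellation bounds on its kernel.

For $\alpha<1$ there are theorems on conditional regularity \cite{CW}, eventual regularity \cite{S,D} and partial regularity \cite{CH} for SQG. The question behind all this work is whether a smooth solution can become singular. For Burgers it can \cite{KNS}, but the mechanism is compression. For incompressible flows much has been learned recently from multiscale constructions. Blow up driven by an external force is known for inviscid IPM \cite{CMZ,ABC}, for inviscid generalized SQG \cite{CDLM}, and for the hypodissipative and classical Navier--Stokes equations \cite{CMZZ,ONS}. In the absence of dissipation the force has been removed, for the Euler equations in \cite{OE} and for IPM by Zheng \cite{Z} and Dai \cite{Dai}. We know of no earlier blow up from smooth finite energy data for \eqref{eq:1}, with either velocity law and any $\alpha>0$, when there is neither a force nor a boundary. We prove the following.

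\begin{theorem}[\bf Blow up for supercritical IPM]\label{thm:main}
Let $0<\alpha\le10^{-6}$. For every sufficiently large $M$ there are an odd $\theta_0\in C^\infty(\TT^2)$ and a time $0<T\le 2M^{-99/100}$ with
\[
\|\theta_0-M\sin x_2\|_{C^j}\le C_j\exp\big(-M^{1/100}/3\big)\quad\text{for all }j\ge0,
\]
such that the solution of \eqref{eq:1}--\eqref{eq:2} is smooth on $\TT^2\times[0,T)$ and
\[
\limsup_{t\to T}\partial_2\theta(0,t)=\infty,\qquad
\limsup_{t\to T}\|\theta(\cdot,t)\|_{C^{1-10^{-4}}}=\infty .
\]
\end{theorem}

\begin{remark}
We do not settle the question for SQG itself, nor for IPM with $10^{-6}<\alpha<1$. The number $10^{-6}$ has not been optimized, but the method needs $\alpha$ small. It also needs the amplitude of a short wave to grow exponentially, which the odd symbol of the SQG law prevents at leading order. For SQG the theorem says that no proof of regularity for all $\alpha>0$ can rest only on incompressibility, the $L^p$ maximum principles and singular integral bounds.
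\end{remark}

Like the constructions just cited, ours adds wave packets one after another. A nearly horizontal layer with heavy fluid on top amplifies a much finer wave, which becomes the next layer. This scheme originates with C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. From Zheng \cite{Z}, who builds on \cite{OE}, we take three devices: the Lagrangian formulation with an independent phase variable, the displacement identity that controls the linearized flow backward in time by an upper bound on $\nabla^2p$, and the use of a lopsided wave profile to keep that bound.

Dissipation creates two obstacles. Without a force every wave must be present at $t=0$, and a wave of frequency $\lambda$ loses a factor of about $e^{-\lambda^\alpha}$ before it is used. More seriously, each packet generates a non-oscillating correction whose size is only a negative power of $\lambda$, and the unstable background would amplify it. In \cite{Z} this correction is found by solving a terminal problem all the way back to $t=0$. Here that would mean running a heat equation backward from data that are not exponentially small.

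Our main idea is to cut time at a moment $s$ when the new wave is still exponentially small. Before $s$ we solve the full nonlinear equation backward, and this smallness pays for the backward diffusion. After $s$ we solve forward. The non-oscillating correction then stays small because the square of the wave grows faster than any perturbation of the background, a principle familiar from nonlinear instability theory \cite{GS,Gr}. A wave that grows so fast has the wrong direction to serve as the next layer. We therefore add an auxiliary wave whose shear turns it into position within a bounded number of $e$-folding times. Both halves of the construction reduce to a contraction in a space of analytic functions, and no expansion beyond leading order is needed. Deleting the dissipative terms gives a short proof of blow up for unforced inviscid IPM as well.

\section{Preliminaries}\label{sec:prelim}

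Throughout, $0<\alpha\le10^{-6}$, the parameter $\Gamma$ exceeds a large absolute constant, and
\[
G=\Gamma^{100}.
\]
The constants $C$, and those implicit in $O(\cdot)$, are absolute. We write $\nabla u=(\partial_ju_i)$, $(a\otimes b)h=(b\cdot h)a$ and $\zeta^\perp=(-\zeta_2,\zeta_1)$. Matrices carry the operator norm, and $\|\cdot\|$ is the norm of $L^2$ or of an operator on $L^2$. Smooth solutions are unique, by the usual $L^2$ estimate.

Let $\Pi$ be the Leray projection, with symbol $\Pi(\zeta)=|\zeta|^{-2}\zeta^\perp\otimes\zeta^\perp$ and $\Pi(0)=I$. Then \eqref{eq:2} reads $u=-\Pi(\theta e_2)$, with symbol $\mm(\zeta)=-\zeta_1\zeta^\perp/|\zeta|^2$. Differentiating \eqref{eq:2} gives
\begin{align}
\nabla u+e_2\otimes\nabla\theta=-\nabla^2p,\qquad |\partial_1\theta|\le2|\nabla u|.\label{eq:darcy}
\end{align}
We use the formula $\LL^\alpha f(x)=c_\alpha\int_{\RR^2}(f(x)-f(x+h))|h|^{-2-\alpha}dh$, in which $c_\alpha\le C\alpha$. Thus
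\begin{align}
c_\alpha\int_{\RR^2}\min\{1,|h|/r\}\,|h|^{-2-\alpha}dh\le Cr^{-\alpha}.\label{eq:kernel}
\end{align}
Working \emph{in units $(\ell,\kappa)$} means writing $\theta(x,t)=\ell\kappa\,\tilde\theta(x/\ell,\kappa t)$ and dropping the tilde. The torus then has side $2\pi/\ell$, the gradients of $\theta$ and $u$ are divided by $\kappa$, and the dissipation acquires the coefficient $\nu=\kappa^{-1}\ell^{-\alpha}$.

We next write the equation for a perturbation. Let $\bt$ be a smooth solution with velocity $\bu$ and pressure $\bar p$. Let $X(t,y)$ be its flow, normalized by $X(s,y)=y$, and put
\[
F=\nabla X,\qquad R=\nabla_y(\bt\circ X)=F^T(\nabla\bt)\circ X .
\]
Given $\vartheta$ and $U=-\Pi(\vartheta e_2)$, let $q=\vartheta\circ X$ and $v=F^{-1}(U\circ X)$. Since $\det F=1$, Darcy's law says that $v$ is divergence free and $F^TFv+qF^Te_2$ is a gradient. Therefore
\begin{align}
v=\cV q:=-\cK^{-1}\Pi(qF^Te_2),\qquad \cK=\Pi F^TF\,\Pi+I-\Pi.\label{eq:V}
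\end{align}
The operator $\cK$ is coercive and commutes with $\Pi$. The fractional Laplacian becomes
\begin{align}
\cL q(y)=\int_{\RR^2}J(y,h)\big(q(y)-q(y+h)\big)dh,\qquad J(y,h)=\frac{c_\alpha}{|X(y+h)-X(y)|^{2+\alpha}}.\label{eq:L}
\end{align}
Then $\bt+\vartheta$ is a solution if and only if
\begin{align}
\partial_tq+R\cdot\cV q+\cV q\cdot\nabla q+\nu\cL q=0.\label{eq:q}
\end{align}

We shall solve \eqref{eq:q} in spaces of analytic functions. On a rectangular torus with variables $y\in\RR^2$, or $(y,\sigma)\in\RR^3$, and all periods at least $1$, set
\[
\|f\|_{j,\rho}=\sum_{I}\frac{\rho^{|I|}}{I!}\|\partial^If\|_{H^j},\qquad 0<\rho\le1 .
\]
The Leibniz rule, the embedding $H^2\subset L^\infty$ and the inequality $n\rho'^{\,n-1}\le\rho^n/(\rho-\rho')$ give
\begin{align}
\|fg\|_{3,\rho}&\le C\big(\|f\|_{3,\rho}\|g\|_{2,\rho}+\|f\|_{2,\rho}\|g\|_{3,\rho}\big),\label{eq:product}\\
\|f\|_{4,\rho'}&\le C(\rho-\rho')^{-1}\|f\|_{3,\rho},\qquad \rho'<\rho,\label{eq:cauchy}
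\end{align}
uniformly in the periods. By Taylor's formula, $f$ extends holomorphically to the strip of width $\rho$, where $|f|+|\nabla f|\le C\|f\|_{3,\rho}$.

Let $\cB$ be a bounded operator on a closed translation invariant subspace of $L^2$, or between two such subspaces, that commutes with translations in $\sigma$. For $z\in\RR^2$ let $\cB_z=\mathsf T_z\cB\mathsf T_{-z}$, where $\mathsf T_zf(y)=f(y+z)$. We write $[\cB]\le b$ if $z\mapsto\cB_z$ extends holomorphically to the polydisc $\Delta=\{|z_1|,|z_2|<2\}$ with $\|\cB_z\|\le b$. Functions of $y$ are regarded as multiplication operators. Fourier multipliers satisfy $\cB_z=\cB$.

\begin{lemma}[\bf Operators on analytic functions]\label{lem:op}
{\rm(a)} If $[\cB]\le b$, then $\|\cB f\|_{j,\rho}\le Cb\|f\|_{j,\rho}$ for $j\le4$ and $\rho\le1$.

{\rm(b)} Let $\cA(t)$, $0\le t\le T$, be a continuous family such that $\cA_z(t)$ is holomorphic on $\Delta$ and $\|\cA_z(t)-\cA(t)\|\le\delta$. Suppose that the propagator of $w'=\cA(t)w$ satisfies $\|\cU(t,t')\|\le K$ for $t'\le t$, and that $K\delta T\le1$. Then $[\cU(t,t')]\le3K$.
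\end{lemma}

The next lemma is a form of the abstract Cauchy--Kowalevski theorem \cite{N,A}.

\begin{lemma}[\bf Existence of analytic solutions]\label{lem:CK}
Let $w_0$ be continuous on $[0,T]$ with $\|w_0(t)\|_{4,1}\le L$. Let $\mathcal N(t,t')$ be linear and $\mathcal Q(t,t')$ bilinear maps, continuous in $(t,t')$, such that for all $\rho\le1$
\[
\|\mathcal Nf\|_{3,\rho}\le\delta_1\|f\|_{4,\rho},\qquad
\|\mathcal Q(f,g)\|_{3,\rho}\le\delta_2\big(\|f\|_{4,\rho}\|g\|_{3,\rho}+\|f\|_{3,\rho}\|g\|_{4,\rho}\big).
\]
If $\delta=T(\delta_1+L\delta_2)$ is below an absolute constant, then Picard iteration for
\[
w(t)=w_0(t)+\int_0^t\Big(\mathcal N(t,t')w(t')+\mathcal Q(t,t')\big(w(t'),w(t')\big)\Big)dt'
\]
converges to a solution on $[0,T]$, and $\|w(t)-w_0(t)\|_{3,1/4}\le C\delta L$.
\end{lemma}

We now describe the solutions to which a packet can be added. For a solution $\theta$ with pressure $p$, let $H[\theta](t)$ be the least $H\ge0$ such that $\nabla^2p(\cdot,t)\le HI$ everywhere. The quantity
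\[
b_G[\theta](t)=\|\nabla u\|_{L^\infty}+\big(\|\nabla\theta\|_{L^\infty}-G\big)_++|\nabla\theta(0,t)-Ge_2|
\]
measures how far $\theta$ is from a stratification at rest whose largest gradient is $Ge_2$, attained at the origin.

\begin{definition}[\bf Admissible background]\label{def:adm}
Let $1\le\lambda\le G^{4500}$, $s\ge0$ and $S=s+(\Gamma+1)/G\le1$. An odd smooth solution $\bt$ on $[0,S]$ is $(\Gamma,\lambda,s)$-admissible if the following hold.
\begin{enumerate}
\item[(A1)] The gradients $\nabla\bt$, $\nabla\bu$ extend holomorphically to $|\Im x|<1/\lambda$, where $|\nabla\bt|+|\nabla\bu|\le G^3$. The flow $\Phi$ of $\bu$ starting at time $0$ satisfies $|\nabla\Phi|\le G^3$ on $\TT^2\times[0,S]$.
\item[(A2)] We have $\int_0^sH[\bt]\,dt\le\Gamma/50$, and $\|\nabla\bt(t)\|_{L^\infty}\le4(S-t)^{-3/2}$ for $t\le s$.
\item[(A3)] For $s\le t\le S$ we have $b_G[\bt](t)\le10\,G\big(\Gamma^{-3}+e^{G(t-s)-\Gamma}\big)$.
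\end{enumerate}
\end{definition}

The velocity of an odd solution is odd, so the origin is a fixed point of its flow.

\begin{lemma}[\bf Slow variation of the coefficients]\label{lem:slow}
Assume {\rm(A1)}, and use units $(\ell,1)$ with $\ell\le\lambda^{-1}G^{-100}$. For $0\le t\le S$ we have $|F|=|F^{-1}|\le G^6$ and $|R|\le G^9$. The functions $F$, $R$, $\partial_tR$ and $X^{-1}$ extend holomorphically to the strip of width $4$, and there
\[
|\nabla F|+|\nabla R|+|\nabla\partial_tR|\le G^{-70},\qquad |\Im X^{-1}(x)|\le2G^6|\Im x|.
\]
Moreover $J(y+z,h)$ is holomorphic in $z\in\Delta$, with $|J(y+z,h)-J(y,h)|\le G^{-60}J(y,h)$.
\end{lemma}

The three lemmas are proved in the Appendix.

\section{Proof of Main Theorem}\label{sec:proof}

The singular solution is a limit of exact solutions, each obtained from the previous one by adding two wave packets. We first show how to add one.

\subsection{Adding a wave packet}
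Let $\bt$ be $(\Gamma,\lambda,s)$-admissible. Let $\xi_0$ be one of the unit vectors $(-1,0)$ and $(2,1)/\sqrt5$, and put $\gamma=(\xi_0\cdot e_1)^2\in\{1,4/5\}$. The wave vector and amplitude of a short wave at the origin are defined on $[s,S]$ by
\begin{align}
\xi'=-\nabla\bu(0,t)^T\xi,\qquad a'=-a\,\mm(\xi)\cdot\nabla\bt(0,t),\qquad \xi(s)=\xi_0,\quad a(s)=1.\label{eq:ray}
\end{align}
Given $\omega_0>0$, set
\[
\omega(t)=\omega_0e^{\gamma G(t-s)},\qquad g(t)=G\omega_0\,a(t)\xi(t).
\]

\begin{proposition}[\bf One packet]\label{prop:packet}
We have $C^{-1}G\omega\le|g|\le CG\omega$. If $\omega(S)\le\Gamma^6$, then there is an odd smooth solution $\bt+\vartheta$ on $[0,S]$, with velocity $\bu+U$, that has the following properties.
\begin{enumerate}
\item[(i)] The functions $\vartheta$, $U$ extend holomorphically to $|\Im x|<\lambda^{-1}G^{-110}$. In this strip
\[
|\vartheta|+|\nabla\vartheta|+|\nabla U|\le e^{-\Gamma/2}\ \text{ for }t\le s,\qquad |\nabla\vartheta|+|\nabla U|\le G^{3/2}\ \text{ for }t\ge s.
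\]
\item[(ii)] On $\TT^2\times[s,S]$ there is a function $\phi$ with $-2\Gamma^{-6}\le\phi\le1$ and $\phi(0,t)=1$ such that
\[
|\nabla\vartheta-\phi g|+|\nabla U-\phi\,\mm(g)\otimes g|\le\Gamma^{-20}G\omega .
\]
\item[(iii)] The flow $\tilde\Phi$ of $\bu+U$ starting at time $0$ satisfies $\sup|\nabla\tilde\Phi|\le C(1+\omega(S))\sup|\nabla\Phi|$.
\end{enumerate}
\end{proposition}

We prescribe $\vartheta$ at time $s$ and solve away from $s$ in both directions. Put
\[
\ell=\lambda^{-1}G^{-100},\qquad N=\lceil\Gamma^6\rceil,
\]
and choose $k\in[G,2G]$ with $k\xi_0/(N\ell)\in\ZZ^2$. Since $k/\ell\le G^{4602}$ and $\alpha\le10^{-6}$,
\begin{align}
\big(G^{106}k/\ell\big)^\alpha\le\Gamma^{1/2}.\label{eq:alpha}
\end{align}
The profile of the wave is the odd, $2\pi N$-periodic function
\[
f(\sigma)=\frac{2}{N-1}\sum_{j=1}^{N-1}\frac{N-j}{j}\sin\frac{j\sigma}{N}.
\]
Its derivative is $(K_N(\sigma/N)-1)/(N-1)$, where $K_N$ is the Fej\'er kernel and $0\le K_N\le N$. Hence
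\begin{align}
-2\Gamma^{-6}\le f'\le1=f'(0).\label{eq:profile}
\end{align}
The frequencies of $f$ lie in $[-1,1]$, and its $L^2$ norm over a period is at most $CN^{1/2}$. The envelope $\chi$ is the periodization of $e^{-|y|^2}$ over $(2\pi/\ell)\ZZ^2$, normalized by $\chi(0)=1$. It is even, and $0<\chi\le1$ because its Fourier coefficients are positive. In the original variables we set
\begin{align}
\vartheta(x,s)=\ell Gk^{-1}\omega_0\,\chi(x/\ell)\,f(k\xi_0\cdot x/\ell).\label{eq:seed}
\end{align}
This is a function on $\TT^2$ by the choice of $k$.

\subsection*{The case $t\ge s$}
We use units $(\ell,G)$ and the time variable $\tau=G(t-s)\in[0,\Gamma+1]$. The bounds of Lemma~\ref{lem:slow} on $\nabla F$ and $\nabla R$ remain valid. Let $\beta(\tau)=\Gamma^{-2}+e^{\tau-\Gamma}$, so that $\beta\le C$ and $\int_0^{\Gamma+1}\beta\,d\tau\le C$. By (A3), \eqref{eq:darcy} and Gr\"onwall's inequality,
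\begin{align}
|F-I|+|F^{-1}-I|+|\partial_1\bt|\le C\beta,\qquad |\nabla\bt|\le1+C\beta.\label{eq:window}
\end{align}
With Lemma~\ref{lem:slow} this gives $[F]+[R]\le C$, and $[J(\cdot,h)]\le Cc_\alpha|h|^{-2-\alpha}$.

Define
\[
\Xi=F^{-T}\xi_0,\qquad v_0=-\frac{e_2\cdot F\xi_0^\perp}{|F\xi_0^\perp|^2}\,\xi_0^\perp,\qquad \mathsf a=\exp\Big(-\int_0^\tau R\cdot v_0\,d\tau'\Big).
\]
Since $F\xi_0^\perp=\Xi^\perp$, we have $Fv_0=\mm(\Xi)$. In particular $\Xi=\xi$ and $\mathsf a=a$ at $y=0$. The unit vector $n=\Xi/|\Xi|$ equals $\xi_0+O(\beta)$, and $-R\cdot v_0=(n_1^2\partial_2\bt-n_1n_2\partial_1\bt)\circ X$, with $n$ evaluated at the label $y$. So \eqref{eq:window} and (A3) give
\begin{align}
-R\cdot v_0\le\gamma+C\beta\ \text{ for all }y,\qquad -R\cdot v_0=\gamma+O(\beta)\ \text{ at }y=0.\label{eq:rate}
\end{align}
The second estimate proves the first assertion of the proposition.

We treat the phase as an independent variable $\sigma\in\RR/2\pi N\ZZ$, and write $A^\flat(y)=A(y,k\xi_0\cdot y)$. On functions of $(y,\sigma)$, let $\Pi$ multiply $e^{i\zeta\cdot y+ij\sigma/N}$ by $\Pi(\zeta+jk\xi_0/N)$. Define $\cK$ and $\cV$ by \eqref{eq:V}. Define $\cL$ by \eqref{eq:L}, with the shift $(y,\sigma)\mapsto(y+h,\sigma+k\xi_0\cdot h)$. These operators preserve each harmonic in $\sigma$, and the restriction $A\mapsto A^\flat$ intertwines them with the original ones. With $D=k^{-1}\nabla_y+\xi_0\partial_\sigma$, the function $q=k^{-1}A^\flat$ therefore solves \eqref{eq:q} and matches \eqref{eq:seed}, provided that
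\begin{align}
\partial_\tau A+R\cdot\cV A+\cV A\cdot DA+\nu\cL A=0,\qquad A|_{\tau=0}=\omega_0\,\chi(y)f(\sigma).\label{eq:lift}
\end{align}

We need three estimates on the operators. First, $\|\cK^{-1}\|\le C$ by \eqref{eq:window}, so Lemma~\ref{lem:slow} and a Neumann series give
\begin{align}
[\cK^{-1}]+[\cV]+[v_0]\le C,\qquad \|\cV_z-\cV\|+\|(v_0)_z-v_0\|\le CG^{-70}\quad(z\in\Delta).\label{eq:Vbound}
\end{align}
Second, the difference between $A$ and its shift has $\|\cdot\|_{3,\rho}$ norm at most $C\min\{1,k|h|\}\|A\|_{4,\rho}$. By Lemma~\ref{lem:op}(a), \eqref{eq:kernel} and \eqref{eq:alpha},
\begin{align}
\nu\|\cL A\|_{3,\rho}\le CG^{-1}(k/\ell)^\alpha\|A\|_{4,\rho}\le C\Gamma^{-99}\|A\|_{4,\rho}.\label{eq:Lbound}
\end{align}
Third, let $\langle\cdot\rangle$ denote the mean in $\sigma$, and suppose that $\langle W\rangle=0$. The matrix $\Pi_0=\Pi(\xi_0)$ satisfies $\Pi_0v_0=v_0$ and $\Pi_0(F^TFv_0+F^Te_2)=0$. With $E=\Pi-\Pi_0$ it follows that
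\[
\cV W-v_0W=E(v_0W)-\cK^{-1}\Big(E\big((F^TFv_0+F^Te_2)W\big)+\Pi F^TF\,E(v_0W)\Big).
\]
For $j\ne0$ the symbol of $E$ is bounded by $CN|\zeta|/k$. Hence
\begin{align}
\|(\cV-v_0)W\|_{i,\rho}\le CNk^{-1}\|W\|_{i+1,\rho},\qquad i=2,3.\label{eq:wkb}
\end{align}

We look for a solution of \eqref{eq:lift} of the form
\[
A=\omega W+k^{-1/2}\omega^2B,\qquad \langle W\rangle=0,\quad \partial_\sigma B=0.
\]
Note that $\omega\le\Gamma^6$ and $k^{-1/2}\omega\le1$. The nonlinear term equals $\omega^2(E_1+E_2)$, where
\[
E_1=k^{-1}\cV(A/\omega)\cdot\nabla_y(A/\omega)+(\xi_0\cdot\cV W)\,\partial_\sigma W,\qquad
E_2=k^{-1/2}\omega\,(\xi_0\cdot\cV B)\,\partial_\sigma W .
\]
Since $\langle E_2\rangle=0$, equation \eqref{eq:lift} is the system
\begin{align}
\partial_\tau W+(\gamma+R\cdot v_0)W&=-R\cdot(\cV-v_0)W-\nu\cL W-\omega\big(E_1-\langle E_1\rangle+E_2\big),\label{eq:W}\\
\partial_\tau B+(2\gamma+R\cdot\cV)B&=-\nu\cL B-k^{1/2}\langle E_1\rangle,\label{eq:B}
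\end{align}
with data $W=\chi f$, $B=0$.

The propagator of the left side of \eqref{eq:W} is bounded by $C$ on $L^2$, by \eqref{eq:rate}. On functions of $y$ alone we have $R\cdot\cV q=(U\cdot\nabla\bt)\circ X$, so $\|R\cdot\cV\|\le\|\nabla\bt\|_{L^\infty}\le1+C\beta$. Because $2\gamma\ge1$, the propagator of the left side of \eqref{eq:B} is also bounded by $C$. This is where we use that the wave grows at nearly the maximal rate. By \eqref{eq:Vbound} and Lemma~\ref{lem:op}, both propagators are bounded by $C$ in the analytic norms.

We apply Lemma~\ref{lem:CK} to the Duhamel form of \eqref{eq:W}--\eqref{eq:B}. The free solution is $(W_0,0)$ with $W_0=e^{-\gamma\tau}\mathsf a\,\chi f$, so $L=CN^{1/2}\le C\Gamma^3$. By \eqref{eq:Lbound} and \eqref{eq:wkb} we may take $\delta_1=C\Gamma^{-94}$. Since $\xi_0\cdot v_0=0$, we have $\xi_0\cdot\cV W=\xi_0\cdot(\cV-v_0)W$. Thus \eqref{eq:product} and \eqref{eq:wkb} show that $E_1$ obeys the bilinear bound of Lemma~\ref{lem:CK} with constant $CN/k$. The term $E_2$ obeys it with constant $Ck^{-1/2}\omega$. So we may take
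\[
\delta_2=C\big(\Gamma^6Nk^{-1}+\Gamma^{12}k^{-1/2}+Nk^{-1/2}\big)\le C\Gamma^{-38}.
\]
With $T=\Gamma+1$ we get $\delta\le C\Gamma^{-34}$. Hence a solution exists, and
\begin{align}
\|A-\omega W_0\|_{3,1/4}+\|\cV A-\omega v_0W_0\|_{3,1/4}\le C\Gamma^{-31}\omega,\label{eq:Aerr}
\end{align}
where we used \eqref{eq:wkb} once more. The iteration preserves reality and oddness in $(y,\sigma)$.

Define $\phi(X(\tau,y),\tau)=\chi(y)f'(k\xi_0\cdot y)$. It has the bounds stated in (ii), by \eqref{eq:profile}. With $v=\cV q=k^{-1}(\cV A)^\flat$, estimate \eqref{eq:Aerr} gives
\begin{align}
\nabla q=\omega_0\mathsf a\,(\phi\circ X)\,\xi_0+O(\Gamma^{-30}\omega),\qquad
\nabla v=\omega_0\mathsf a\,(\phi\circ X)\,v_0\otimes\xi_0+O(\Gamma^{-30}\omega).\label{eq:grad}
\end{align}
Now $(\nabla\vartheta)\circ X=F^{-T}\nabla q$ and $(\nabla U)\circ X=\nabla(Fv)F^{-1}$, and the term containing $\nabla F$ is negligible by Lemma~\ref{lem:slow}. So these gradients equal $\omega_0\mathsf a\,(\phi\circ X)$ times $\Xi$ and $\mm(\Xi)\otimes\Xi$ respectively, up to $O(\Gamma^{-30}\omega)$. The $y$-derivatives of $\Xi$ and $e^{-\gamma\tau}\mathsf a$ are $O(\Gamma G^{-70})$, and $|y|\chi(y)\le C$ on the fundamental domain centered at $0$. We may therefore replace $\Xi$ and $\mathsf a$ by their values $\xi$ and $a$ at the origin. Returning to the original units proves (ii).

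Finally, $\|A\|_{3,1/4}+\|\cV A\|_{3,1/4}\le C\Gamma^9$. So $q$, $v$ and their gradients are holomorphic and $O(\Gamma^9)$ for $|\Im y|<1/(8k)$. By Lemma~\ref{lem:slow}, $X^{-1}$ maps $|\Im x|<G^{-10}$ into this strip, where $|F|+|F^{-1}|\le C$. This proves (i) for $t\ge s$.

\subsection*{The case $t\le s$}
We now use units $(\ell/k,1)$, so $\nu=(k/\ell)^\alpha$, and there is no phase variable. The terminal value \eqref{eq:seed} becomes $q(y,s)=G\omega_0\chi(y/k)f(\xi_0\cdot y)$. Since $\omega_0\le\Gamma^6e^{-4\Gamma/5}$,
\begin{align}
\|q(s)\|_{4,1}\le G^3\omega_0\le G^4e^{-4\Gamma/5}.\label{eq:small}
\end{align}

Split $\cL=\cL'+\cL''$ according to whether $|h|>G^{-100}$ or $|h|\le G^{-100}$. On the first region $|X(y+h)-X(y)|\ge G^{-106}$. The kernel of $\cL'$ is symmetric and $X$ preserves area, so Schur's test and \eqref{eq:alpha} give
\begin{align}
\nu\|\cL'\|\le C\nu G^{106\alpha}\le C\Gamma^{1/2}.\label{eq:far}
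\end{align}
On the second region we use $[J(\cdot,h)]\le C(G^6/|h|)^{2+\alpha}$ and $\|q-\mathsf T_hq\|_{3,\rho}\le C|h|\|q\|_{4,\rho}$ to get
\begin{align}
\nu\|\cL''q\|_{3,\rho}\le G^{-80}\|q\|_{4,\rho}.\label{eq:near}
\end{align}

Following \cite{Z}, we introduce a divergence free displacement $Z$ and write $q=Q-R\cdot Z$. If
\begin{align}
\partial_tZ=\cV q,\qquad
\partial_tQ=-\nu\cL'q+\partial_tR\cdot Z-\nu\cL''q-\cV q\cdot\nabla q,\label{eq:QZ}
\end{align}
then $q$ solves \eqref{eq:q}. We take $Z(s)=0$ and $Q(s)=q(s)$. Let $\cA(t)$ be the linear operator on $(Q,Z)$ obtained by dropping the last two terms of \eqref{eq:QZ}. We estimate its propagator backward in time.

Let $(Q,Z)$ solve this linear system, and define $\eta$ by $\eta\circ X=FZ$. Then $\eta$ is divergence free and $(\partial_t+\bu\cdot\nabla)\eta=(\nabla\bu)\eta-\Pi(\vartheta e_2)$, where $\vartheta=Q\circ X^{-1}-\nabla\bt\cdot\eta$. By \eqref{eq:darcy},
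\[
\frac12\frac{d}{dt}\|\eta\|^2=-\int\eta\cdot(\nabla^2\bar p)\eta\,dx-\int\eta_2\,Q\circ X^{-1}dx\ge-H[\bt]\|\eta\|^2-\|Q\|\|\eta\|.
\]
Only an upper bound on $\nabla^2\bar p$ enters here. Let $\psi(t)=2(S-t)^{-3/4}$. This function is increasing, satisfies $1\le\psi\le G$ on $[0,s]$, and has integral at most $8$. By (A2), $|\nabla\bt|\le\psi^2$. In the present units $|\nabla^2\bt|\le1$ by (A1), so $|\LL^\alpha\nabla\bt|\le C\psi^2$ by \eqref{eq:kernel}. Since $\partial_tR=-\nu F^T(\LL^\alpha\nabla\bt)\circ X$, we obtain from \eqref{eq:far}
\[
\|\partial_tQ\|\le C\Gamma^{1/2}\big(\|Q\|+\psi^2\|\eta\|\big).
\]
Consequently $\mathcal E=\|Q\|+\psi\|\eta\|$ satisfies $-\mathcal E'\le(H[\bt]+C\Gamma^{1/2}\psi)\mathcal E$; the term containing $\psi'$ has the favorable sign. Put
\[
\mu(t)=\exp\int_t^s\big(H[\bt]+C\Gamma^{1/2}\psi\big)dt'.
\]
By (A2), $\mu\le e^{\Gamma/10}$. We also have $G^{-6}\le\mathcal E/(\|Q\|+\|Z\|)\le G^7$. So the backward propagator for $(Q,Z)/\mu$ is bounded on $L^2$ by $K=CG^{13}$.

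Since $\|\cK^{-1}\|\le G^{12}$, Lemma~\ref{lem:slow} gives for $z\in\Delta$
\[
\|\cK_z-\cK\|\le CG^{-64},\qquad \|\cV_z-\cV\|\le CG^{-34},\qquad \|\cA_z-\cA\|\le G^{-24}.
\]
By Lemma~\ref{lem:op}, the propagator is bounded by $CG^{13}$ in the analytic norms.

We apply Lemma~\ref{lem:CK}, with time reversed and $T=s\le1$, to the Duhamel form of \eqref{eq:QZ} for $(Q,Z)/\mu$. By \eqref{eq:small}, \eqref{eq:near} and \eqref{eq:product} we may take
\[
L=e^{-3\Gamma/4},\qquad \delta_1=G^{-50},\qquad \delta_2=G^{C}e^{\Gamma/10}.
\]
So $\delta$ is small, and an odd solution exists with $\|(Q,Z)\|_{3,1/4}\le2e^{\Gamma/10}e^{-3\Gamma/4}$. Powers of $G$ are absorbed by the exponential, and therefore
\begin{align}
\|q\|_{3,1/4}+\|\cV q\|_{3,1/4}\le e^{-3\Gamma/5}.\label{eq:back}
\end{align}
Composing with $X^{-1}$ by means of Lemma~\ref{lem:slow} proves (i) for $t\le s$. The forward and backward solutions agree at $t=s$, and the equation shows that together they are smooth in time.

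\subsection*{The flow map}
It remains to prove (iii). Write $\tilde\Phi(t)=X(t)\circ Y(t)$. Then $\partial_tY=v(t,Y)$ with $v=\cV q$, and $Y(0)=\Phi(s)$. For $t\le s$, estimate \eqref{eq:back} shows that $Y(t)-\Phi(s)$ is $O(G^3e^{-3\Gamma/5})$ in $C^1$, in the units used there. As $\Phi(t)=X(t)\circ\Phi(s)$ and $|\nabla F|\le1$, we get $|\nabla\tilde\Phi(t)-\nabla\Phi(t)|\le1$.

For $t\ge s$, by \eqref{eq:grad} the matrix $\nabla Y$ solves a linear equation in $\tau$ with coefficient $c(\tau)\,\xi_0^\perp\otimes\xi_0+O(\Gamma^{-30}\omega)$, where $|c|\le C\omega$. The matrix $\xi_0^\perp\otimes\xi_0$ is constant and has square zero. So the first term has a propagator bounded by $C(1+\omega(S))$. The error changes this bound by at most a factor $3$, because $\Gamma^{-30}(1+\omega(S))^2\le\Gamma^{-17}$. Since $|F|\le C$ for $t\ge s$, this proves (iii) and Proposition~\ref{prop:packet}. \qed

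\subsection{Passing from one layer to the next}
Let $\Gamma_0=M^{1/100}$ and
\[
\Gamma_{n+1}=\Gamma_n^{20/19},\qquad G_n=\Gamma_n^{100},\qquad \lambda_n=G_n^{4180}.
\]
Then $G_{n+1}=\Gamma_{n+1}^5G_n$ and $\lambda_{n+1}=\lambda_nG_n^{220}$. We construct times $s_n$ and $S_n=s_n+(\Gamma_n+1)/G_n$, with $s_n<s_{n+1}<S_{n+1}<S_n$, and odd smooth solutions $\theta^n$ on $[0,S_n]$ that satisfy:
\begin{enumerate}
\item[(I1)] $|\nabla\theta^n|+|\nabla u^n|\le G_n^2$ in the strip $|\Im x|<1/\lambda_n$, and the flow $\Phi^n$ obeys $|\nabla\Phi^n|\le G_n^2$;
\item[(I2)] $\int_0^{s_n}H[\theta^n]\,dt\le\Gamma_n/100$, and $\|\nabla\theta^n(t)\|_{L^\infty}\le(2-2^{-n})(S_n-t)^{-3/2}$ for $t\le s_n$;
\item[(I3)] $b_{G_n}[\theta^n]\le\Gamma_n^{-3}G_n$ on $[s_n,S_n]$.
\end{enumerate}
These hold for $n=0$ with $s_0=0$ and the explicit solution $\theta^0=Me^{-t}\sin x_2$, $u^0=0$. Assume them for some $n$. We drop the index $n$ from the parameters, use a prime for $n+1$, and again write $\tau=G(t-s)$. The solution $\theta^n$ is $(\Gamma,\lambda,s)$-admissible.

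\subsection*{The auxiliary wave}
Apply Proposition~\ref{prop:packet} to $\theta^n$ with $\xi_0=-e_1$ and $\omega_0=e^{-\Gamma}$, and call the result $\theta^*$. By (I3) and \eqref{eq:ray}, $\xi=-e_1+O(\Gamma^{-2})$ and $a=e^\tau(1+O(\Gamma^{-1}))$. Hence $g=-Ge^{\tau-\Gamma}(e_1+O(\Gamma^{-1}))$. Since $\mm(-e_1)=-e_2$, property (ii) gives
\begin{align}
G^{-1}\nabla u^*(0,t)=e^{\tau-\Gamma}e_2\otimes e_1+O\big(\Gamma^{-3}+\Gamma^{-1}e^{\tau-\Gamma}\big),\qquad
b_G[\theta^*]\le G\big(\Gamma^{-3}+4e^{\tau-\Gamma}\big).\label{eq:aux}
\end{align}
Together with (i) and (iii), this shows that $\theta^*$ is $(\Gamma,\lambda G^{110},s)$-admissible. It also gives $|\nabla\theta^*|+|\nabla u^*|\le CG$ on $\TT^2\times[s,S]$.

\subsection*{The main wave}
Consider \eqref{eq:ray} for the background $\theta^*$ with $\xi_0=(2,1)/\sqrt5$. By \eqref{eq:aux},
\[
\sqrt5\,\xi=(2-e^{\tau-\Gamma},1)+O(\Gamma^{-1}),\qquad 0\le\tau\le\Gamma+1.
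\]
So $\xi_2>0$ throughout, and $\xi_1$ vanishes at some $\tau\in(\Gamma,\Gamma+9/10)$. Let $s'$ be the corresponding time. Choose $\omega_0$ so that $g(s')=G'e_2$. By the first assertion of Proposition~\ref{prop:packet},
\[
\omega(S)\le CG'/G=C\Gamma'^{\,5}\le\Gamma^6 .
\]
So the proposition applies to $\theta^*$, and we let $\theta^{n+1}$ be the resulting solution. Since
\begin{align}
G(S'-s')=(\Gamma'+1)\Gamma'^{\,-5}\le2\Gamma'^{\,-4},\label{eq:short}
\end{align}
we have $S'<S$, and we restrict $\theta^{n+1}$ to $[0,S']$. By (i), applied twice,
\begin{align}
|\theta^{n+1}-\theta^n|+|\nabla(\theta^{n+1}-\theta^n)|+|\nabla(u^{n+1}-u^n)|\le2e^{-\Gamma_n/2}\label{eq:incr}
\end{align}
for $t\le s_n$ and $|\Im x|<1/\lambda_{n+1}$. We now verify the three hypotheses.

For (I1), property (i) bounds the gradients in the new strip by $G^2+2G^{3/2}\le G'^{\,2}$. Property (iii) bounds the gradient of the flow by $C\Gamma'^{\,5}G^2\le G'^{\,2}$.

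For (I2), note that $\mm(g)+e_2=g_2\,g/|g|^2$. So \eqref{eq:darcy} and (ii) give, on $[s,S']$,
\[
\nabla^2p^{n+1}=-\phi\,g_2\,\frac{g\otimes g}{|g|^2}+O(G).
\]
Here $0<g_2\le CG\Gamma^6$ and $\phi\ge-2\Gamma^{-6}$. Hence $H[\theta^{n+1}]\le CG$ on this interval, although $\nabla^2p^{n+1}$ itself is as large as $G'$. Using \eqref{eq:incr} on $[0,s]$, we find
\[
\int_0^{s'}H[\theta^{n+1}]\,dt\le\Gamma/100+1+C\Gamma\le\Gamma'/100.
\]
On $[0,s]$ the gradient bound in (I2) follows from \eqref{eq:incr}, because $S'<S\le1$ and $4e^{-\Gamma_n/2}\le2^{-n}$. On $[s,s']$ we have
\[
|\nabla\theta^{n+1}|\le CG'\le\Gamma^{106}\le(S-s)^{-3/2}\le(S'-t)^{-3/2}.
\]

For (I3), equation \eqref{eq:ray} gives $|dg/d\tau|\le C|g|$. By \eqref{eq:short}, $g=G'(e_2+O(\Gamma'^{\,-4}))$ on $[s',S']$. Since $\mm(e_2)=0$, also $\mm(g)\otimes g=O(\Gamma'^{\,-4}G')$. The gradients of $\theta^*$ and $u^*$, and the error in (ii), are $O(G)=O(\Gamma'^{\,-5}G')$. As $|\phi|\le1$ and $\phi(0,t)=1$, we conclude that
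\[
b_{G'}[\theta^{n+1}]\le C\Gamma'^{\,-4}G'\le\Gamma'^{\,-3}G'.
\]
This completes the induction.

\subsection{The singular solution}
The times $s_n$ increase strictly to a limit $T\le S_0\le2M^{-99/100}$. By \eqref{eq:incr} and Cauchy's estimates,
\[
\sup_{t\le s_n}\|\theta^{n+1}-\theta^n\|_{C^j}\le C_j\lambda_{n+1}^je^{-\Gamma_n/2}.
\]
Since $\lambda_{n+1}$ is a fixed power of $\Gamma_n$, the sum of the right side over $n\ge m$ is at most $C_je^{-\Gamma_m/3}$. Thus $\theta^n$ converges in every $C^j$, uniformly on compact subintervals of $[0,T)$. The limit $\theta$ is an odd smooth solution on $\TT^2\times[0,T)$. Taking $m=0$ gives the stated bound on $\theta_0=\theta(\cdot,0)$.

Taking $m=n$ and using (I3) and (I1), we obtain
\[
\partial_2\theta(0,s_n)\ge G_n/2,\qquad \|\nabla^2\theta(s_n)\|_{L^\infty}\le C\lambda_nG_n^2.
\]
The first inequality shows that the gradient blows up. Together they show that $\theta(re_2,s_n)-\theta(0,s_n)\ge G_nr/4$ for $r=G_n^{-4181}/C$. The $C^{1-10^{-4}}$ norm of $\theta(s_n)$ is therefore at least $G_n^{1/2}$ for large $n$. Theorem~\ref{thm:main} is proved. \qed

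\section{Appendix}\label{sec:app}

This section contains the proofs of the three lemmas of Section~\ref{sec:prelim}.

\begin{proof}[Proof of Lemma~\ref{lem:op}]
(a) Let $\cB^{(I)}=\partial_z^I\cB_z|_{z=0}$, with $\cB^{(I)}=0$ if $I$ involves $\sigma$. Cauchy's estimates give $\|\cB^{(I)}\|\le2^{-|I|}I!\,b$. Differentiating $\mathsf T_z\cB f=\cB_z\mathsf T_zf$ at $z=0$ gives
\[
\partial^I(\cB f)=\sum_{I'\le I}\binom{I}{I'}\cB^{(I')}\partial^{I-I'}f.
\]
We apply up to four more derivatives in the same way, multiply by $\rho^{|I|}/I!$ and sum. The result is
\[
\|\cB f\|_{j,\rho}\le Cb\sum_{I'}(\rho/2)^{|I'|}(1+|I'|)^4\,\|f\|_{j,\rho}\le Cb\|f\|_{j,\rho}.
\]
(b) The propagator of $\cA_z$ is holomorphic in $z$, and equals $\cU_z$ for real $z$. By Duhamel's formula and Gr\"onwall's inequality its norm is at most $Ke^{K\delta T}\le3K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:CK}]
We may assume $T>0$. Let $d(t,\rho)=1-\rho-t/(2T)$, and use the norm
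\[
\|w\|_*=\sup_{d(t,\rho)>0}\Big(\|w(t)\|_{3,\rho}+d(t,\rho)^{1/2}\|w(t)\|_{4,\rho}\Big).
\]
Then $\|w_0\|_*\le2L$. Let $\|w\|_*,\|\tilde w\|_*\le3L$, and let $e(t,t')$ be the difference of the corresponding integrands. By hypothesis,
\[
\|e(t,t')\|_{3,\rho}\le C\delta T^{-1}d(t',\rho)^{-1/2}\|w-\tilde w\|_* .
\]
Using this at the radius $\rho+d(t',\rho)/2$, together with \eqref{eq:cauchy}, we get
\[
\|e(t,t')\|_{4,\rho}\le C\delta T^{-1}d(t',\rho)^{-3/2}\|w-\tilde w\|_* .
\]
Now $\int_0^td(t',\rho)^{-1/2}dt'\le4T$ and $\int_0^td(t',\rho)^{-3/2}dt'\le4Td(t,\rho)^{-1/2}$. So the integral term has Lipschitz constant $C\delta$ on the ball of radius $3L$, and it vanishes at $w=0$. For small $\delta$ the equation defines a contraction of this ball. Its fixed point satisfies $\|w-w_0\|_*\le C\delta L$. Since $d(t,1/4)>0$ on $[0,T]$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
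A $2\times2$ matrix of determinant one has the same norm as its inverse. So by (A1) the flow of $\bu$ between any two times has gradient at most $G^6$. This gives the bounds on $F$ and $R$.

We first work in units $(1/\lambda,1)$, in which $|\nabla^2\bu|\le CG^3$ for $|\Im x|\le1/2$. Let $y$ be real and let $z$ be complex with $|z|\le G^{-16}$. As long as it remains small, $e(t)=X(t,y+z)-X(t,y)$ satisfies
\[
e'=\nabla\bu(X(t,y),t)\,e+O(G^3|e|^2),\qquad e(s)=z.
\]
Since $S\le1$, Duhamel's formula gives $|e|\le G^6|z|+CG^9\sup|e|^2$. By continuity, $|e|\le2G^6|z|$ on $[0,S]$. Thus $X$ is holomorphic for $|\Im y|<G^{-16}$. The same argument applies to $X^{-1}$, which is also a flow map of $\bu$, and gives the bound on $\Im X^{-1}$.

By \eqref{eq:kernel}, $\lambda^\alpha|\LL^\alpha\nabla\bt|\le G^4$ for $|\Im x|\le1/2$. Hence $F$, $R$ and $\partial_tR=-\lambda^\alpha F^T(\LL^\alpha\nabla\bt)\circ X$ are bounded by $CG^{10}$ for $|\Im y|\le G^{-16}/2$. Their gradients are bounded by $CG^{26}$ on half of this strip. Passing to a unit of length that is smaller by a factor of at least $G^{100}$ gives the stated bounds.

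Finally, for $z\in\Delta$ the vector $X(y+h+z)-X(y+z)$ differs from $X(y+h)-X(y)$ by at most $3G^{-70}|h|$, while $|X(y+h)-X(y)|\ge G^{-6}|h|$. Writing $|w|^{2+\alpha}=(w\cdot w)^{1+\alpha/2}$ with the principal branch, we obtain the holomorphic extension of $J$ and its bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster and M.~P.~Coiculescu, \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470.

\bibitem{A} K.~Asano, \emph{A note on the abstract Cauchy--Kowalewski theorem}, Proc. Japan Acad. Ser. A \textbf{64} (1988).

\bibitem{CV} L.~Caffarelli and A.~Vasseur, \emph{Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation}, Ann. of Math. \textbf{171} (2010).

\bibitem{CCGO} A.~Castro, D.~C\'ordoba, F.~Gancedo and R.~Orive, \emph{Incompressible flow in porous media with fractional diffusion}, Nonlinearity \textbf{22} (2009).

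\bibitem{CH} M.~Colombo and S.~Haffter, \emph{Estimate on the dimension of the singular set of the supercritical surface quasigeostrophic equation}, arXiv:2012.12006; see also arXiv:2202.12190.

\bibitem{CMT} P.~Constantin, A.~Majda and E.~Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity \textbf{7} (1994).

\bibitem{CW} P.~Constantin and J.~Wu, \emph{Regularity of H\"older continuous solutions of the supercritical quasi-geostrophic equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{25} (2008).

\bibitem{CDLM} D.~C\'ordoba, \'O.~Dom\'inguez, J.~Lucas-Manch\'on and L.~Mart\'inez-Zoroa, \emph{Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime}, arXiv:2608.17192.

\bibitem{CMZ} D.~C\'ordoba and L.~Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.

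\bibitem{CMZZ} D.~C\'ordoba, L.~Mart\'inez-Zoroa and F.~Zheng, \emph{Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$}, Arch. Ration. Mech. Anal. \textbf{250} (2026).

\bibitem{D} M.~Dabkowski, \emph{Eventual regularity of the solutions to the supercritical dissipative quasi-geostrophic equation}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{DKSV} M.~Dabkowski, A.~Kiselev, L.~Silvestre and V.~Vicol, \emph{Global well-posedness of slightly supercritical active scalar equations}, arXiv:1203.6302.

\bibitem{DKV} M.~Dabkowski, A.~Kiselev and V.~Vicol, \emph{Global well-posedness for a slightly supercritical surface quasi-geostrophic equation}, arXiv:1106.2137.

\bibitem{Dai} M.~Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.

\bibitem{Gr} E.~Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. \textbf{53} (2000).

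\bibitem{GS} Y.~Guo and W.~Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. \textbf{48} (1995).

\bibitem{KNS} A.~Kiselev, F.~Nazarov and R.~Shterenberg, \emph{Blow up and regularity for fractal Burgers equation}, Dyn. Partial Differ. Equ. \textbf{5} (2008).

\bibitem{KNV} A.~Kiselev, F.~Nazarov and A.~Volberg, \emph{Global well-posedness for the critical 2D dissipative quasi-geostrophic equation}, Invent. Math. \textbf{167} (2007).

\bibitem{N} T.~Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977).

\bibitem{OE} OpenAI, \emph{Finite time blowup for the Euler equation}, manuscript, 2026.

\bibitem{ONS} OpenAI, \emph{Finite time blowup for Navier--Stokes}, manuscript, 2026.

\bibitem{S} L.~Silvestre, \emph{Eventual regularization for the slightly supercritical quasi-geostrophic equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010).

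\bibitem{Z} F.~Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.

\end{thebibliography}

\end{document}
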